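\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Ha}{{\mathbb H}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tef}{transcendental entire function}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Counting the components of the escaping set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30D05, 37F10}

\begin{abstract}
Rippon and Stallard conjectured that, for a transcendental entire function~$f$, each of the escaping set $I(f)$, the fast escaping set $A(f)$ and its closed subsets $A_R(f)$ is either connected or has uncountably many components. We settle all three cases. The conjecture is true for $I(f)$: if $I(f)$ is disconnected, then every disc that meets the Julia set meets continuum many unbounded components of $I(f)$. It is also true for $A_R(f)$, for every admissible~$R$. It is false for $A(f)$, even among functions with four singular values. We also construct a function for which $A_R(f)$ is connected but is not a spider's web, which answers a question of Bergweiler and Rempe.
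\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a \tef, with iterates $f^n$, Fatou set $F(f)$ and Julia set $J(f)$; see \cite{Ber93} for the basic theory. The \emph{escaping set}
\[
I(f)=\{z: f^n(z)\to\infty \text{ as } n\to\infty\}
\]
was introduced in this generality by Eremenko \cite{E89}. His conjecture that $I(f)$ has no bounded components was disproved by Mart\'i-Pete, Rempe and Waterman \cite{MRW}. This paper is about the number of components.

Much of what is known about $I(f)$ comes from the \emph{fast escaping set} \cite{BH99,RS12}. Write $M(r)=M(r,f)=\max_{|z|=r}|f(z)|$, and let $R(f)$ be the infimum of those $R$ such that $M(r)>r$ for all $r\ge R$. For $R>R(f)$, put
\[
A_R(f)=\{z:|f^n(z)|\ge M^n(R) \text{ for all } n\ge0\},\qquad A(f)=\bigcup_{n\ge0}f^{-n}(A_R(f)).
\]
The set $A(f)$ does not depend on $R$. A connected set is a \emph{spider's web} if it contains the boundaries of an increasing sequence of bounded simply connected domains with union $\C$. By an \emph{unbounded continuum} we mean an unbounded closed connected subset of $\C$.

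The general results on the number of components are due to Rippon and Stallard:
\begin{itemize}
\item each of $I(f)$ and $A(f)$ is connected or has infinitely many components \cite[Theorem~5.2]{RS11};
\item if $I(f)$ is disconnected, then it has infinitely many unbounded components \cite[Theorem~1.3]{RS18};
\item if $I(f)$ is disconnected and $D$ is an open disc meeting $J(f)$, then $I(f)\setminus D$ has uncountably many unbounded components, and the same holds for $A(f)$ \cite[Theorems~1.1 and~1.2]{RSv1}, \cite{RS19}.
\end{itemize}
The last result does not exclude that these components are joined to one another inside~$D$. Rippon and Stallard conjectured that each of $I(f)$, $A(f)$ and $A_R(f)$ is either connected or has uncountably many components; see the introduction and Question~9.1 of \cite{RSv1}. The problem is listed as open in the survey of Bergweiler and Rempe \cite[Section~7]{BR}. Our first theorem proves the conjecture for $I(f)$, in a strong form.

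\begin{theorem}\label{thm:I}
Let $f$ be a \tef\ such that $I(f)$ is disconnected, and let $D$ be an open disc that meets $J(f)$. Then $D$ meets continuum many unbounded components of $I(f)$.

More precisely, there are unbounded continua $\Phi_\tau\subset I(f)\cap J(f)$, for $\tau\in\{0,1\}^{\N}$, which meet $D$ and lie in distinct components of $I(f)$, and $f^n\to\infty$ uniformly on their union.
\end{theorem}

The proof also applies to the escaping points of the Julia set.

\begin{corollary}\label{cor:IJ}
Let $f$ be a \tef. Then each of $I(f)$ and $I(f)\cap J(f)$ is either connected or has uncountably many components.
\end{corollary}

The next theorem proves the conjecture for $A_R(f)$, with no restriction on~$R$.

\begin{theorem}\label{thm:AR}
Let $f$ be a \tef. Then exactly one of the following holds.
\begin{itemize}
\item[(a)] For every $R>R(f)$, the set $A_R(f)$ is a spider's web.
\item[(b)] For every $R>R(f)$, the set $A_R(f)$ has continuum many components.
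\item[(c)] For every $R>R(f)$, the set $A_R(f)$ is connected but is not a spider's web, and it contains continuum many points no two of which lie in a compact connected subset of $A_R(f)$.
\end{itemize}
Case (b) holds if and only if the complement of $A_R(f)$ contains an unbounded continuum for some $R>R(f)$.
\end{theorem}

Case (a) occurs for many functions \cite[Theorem~1.9]{RS12}, and case (b) occurs whenever $f$ is bounded on a curve tending to $\infty$. Bergweiler and Rempe \cite[Section~7]{BR} asked whether $A_R(f)$ can be connected without being a spider's web. It can.

\begin{theorem}\label{thm:c}
There is a \tef\ for which case (c) of Theorem~\ref{thm:AR} holds.
\end{theorem}

\emph{Remarks}\; 1. The preprint \cite[Theorem~1.3]{RSv1} states that if $A_R(f)$ is not a spider's web, then it has uncountably many components for a dense set of~$R$. Theorem~\ref{thm:c} shows that this statement needs a further hypothesis, and Theorem~\ref{thm:AR} identifies that hypothesis exactly. The argument in \cite[Section~5]{RSv1} takes a certain domain, bounded by a path and part of a component of $A_R(f)$, to be bounded. This need not be so when the ends of the path lie in no compact connected subset of $A_R(f)$. None of our proofs uses that statement.

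2. The result recorded in \cite[Section~7]{BR} has a weaker conclusion: for a dense set of $R$, the set $A_R(f)$ contains uncountably many disjoint unbounded connected $F_\sigma$ sets. Theorem~\ref{thm:AR} gives this for every $R>R(f)$. Indeed, for each of the points it provides, one can take the union of the compact connected subsets of $A_R(f)$ containing that point.

\smallskip
For the fast escaping set the conjecture fails, so the disc $D$ cannot be dropped from \cite[Theorem~1.2]{RSv1}.

\begin{theorem}\label{thm:A}
There is a \tef\ $f$, with four critical values and no finite asymptotic values, such that $A(f)$ is disconnected and has only countably many components.
\end{theorem}

To prove Theorem~\ref{thm:I}, we first replace an arbitrary separation of the escaping set by one in which both sides meet $A_R(f)\cap J(f)$ for every $R$. Here we use an idea from \cite{RSv1}, that of pulling back an unbounded continuum of non-escaping points through a Wiman--Valiron rectangle. The new point is to place the rectangle inside one side of the given separation, so that nothing has to be removed from the escaping set. We then construct escaping continua whose iterates visit the two sides in any prescribed order. These visits may slow down the escape, and the example in Theorem~\ref{thm:A} exploits this: one side of its separation can be visited only finitely often by a fast escaping orbit.

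Section~\ref{sec:prelim} contains preliminary results. The separation is improved in Section~\ref{sec:split}, and Theorem~\ref{thm:I} and Corollary~\ref{cor:IJ} are proved in Section~\ref{sec:I}. Theorems~\ref{thm:AR}, \ref{thm:c} and~\ref{thm:A} are proved in Sections~\ref{sec:AR}, \ref{sec:c} and~\ref{sec:A}, which do not depend on Sections~\ref{sec:split} and~\ref{sec:I}. Section~\ref{sec:open} lists some open questions.

\section{Preliminary results}\label{sec:prelim}

We write $D(a,r)=\{z:|z-a|<r\}$ and $\D=D(0,1)$. We use the standard facts that $J(f)$ is perfect, that repelling periodic points and escaping points of $J(f)$ are each dense in $J(f)$, and the \emph{blowing-up property}: there is at most one exceptional point, and any other point lies in $f^n(N)$ for all large $n$ whenever $N$ is an open set meeting $J(f)$.

The sets $A_R(f)$ are closed, decrease as $R$ increases, and satisfy
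\begin{equation}\label{levels}
f^{-n}(A_{M^n(R)}(f))=A_R(f),\quad\text{for } n\in\N.
\end{equation}
The next lemma collects results from \cite[Theorems~1.1, 1.3, 1.4, 1.9(a) and Lemma~7.1(d)]{RS12}; see \cite{BH99} for the non-emptiness.

\begin{lemma}\label{known}
Let $f$ be a \tef\ and let $R>R(f)$.
\begin{itemize}
\item[(a)] The set $A_R(f)$ is non-empty and all its components are unbounded. If $f$ has no multiply connected Fatou components, then the same holds for $A_R(f)\cap J(f)$.
\item[(b)] If $\C\setminus A_R(f)$ has a bounded component, and in particular if $f$ has a multiply connected Fatou component, then $A_R(f)$ and $I(f)$ are spiders' webs.
\item[(c)] If $A_R(f)$ is a spider's web, then so is $A_{R'}(f)$ for every $R'>R(f)$.
\end{itemize}
\end{lemma}

We need some standard plane topology.

\begin{lemma}\label{top}
\begin{itemize}
\item[(a)] An unbounded continuum that meets $\ol{D(0,t)}$ contains an unbounded continuum that lies in $\{z:|z|\ge t\}$ and meets $\partial D(0,t)$.
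\item[(b)] If unbounded continua $\Phi_k$, $k\in\N$, all meet a compact set $K$, then $\bigcap_{l}\ol{\bigcup_{k\ge l}\Phi_k}$ contains an unbounded continuum that meets $K$.
\item[(c)] If $E$ is closed and has no bounded components, and $g$ is a non-constant entire function, then $g^{-1}(E)$ has no bounded components.
\item[(d)] If two disjoint open sets each contain an unbounded continuum, then the complement of their union contains an unbounded continuum.
\item[(e)] An open set that contains an unbounded continuum contains a simple polygonal curve tending to $\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
By the boundary bumping theorem \cite[Chapter~V]{Nad}, if $K'$ is a compact connected subset of the sphere containing $\infty$, then every component of $K'\setminus\{\infty\}$ is an unbounded continuum. For (a), adjoin $\infty$ to the given continuum, remove $D(0,t)$, and let $K'$ be the component containing $\infty$; it meets $\partial D(0,t)$ by the same theorem. For (b), let $K'$ be a Hausdorff limit of a subsequence of the sets $\Phi_k\cup\{\infty\}$.

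In (c), a bounded component would lie in a compact, relatively open subset of $g^{-1}(E)$. Since $g$ is open, the image of this subset would be compact and relatively open in $E$, which is impossible.

In (d), the complement of the union is a closed set separating the two continua, so one of its components separates them \cite[Chapter~V, Theorem~14.3]{New}. A bounded set cannot do so.

For (e), cover the continuum by a locally finite family of discs of radius at most~1, each meeting it and lying in the open set. Their intersection graph is connected, infinite and locally finite, so it contains an infinite simple path. Follow this by a polygonal curve and erase the loops.
\end{proof}

The next lemma is a weak form of a theorem of Heins \cite{Hei}.

\begin{lemma}\label{cover}
Let $g$ be a non-constant entire function, let $\Omega$ be a domain, and let $S$ be a component of $g^{-1}(\Omega)$. Then $g(S)$ meets every compact connected set $L\subset\Omega$ with more than one point.
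\end{lemma}

\begin{proof}
Suppose that $g(S)\cap L=\emptyset$, and take $z_0\in S$. Choose a smoothly bounded domain $\Omega'$, relatively compact in $\Omega$, that contains $L$ and $g(z_0)$. Let $\omega$ be the harmonic measure of $L$ in $\Omega'\setminus L$, extended by $0$ outside $\Omega'$. Then $\omega$ is bounded and subharmonic in $\C\setminus L$, and $\omega(g(z_0))>0$. Since $g(\partial S)\subset\partial\Omega$, the function equal to $\omega\circ g$ in $S$ and to $0$ elsewhere is bounded and subharmonic in $\C$. It is therefore a positive constant, so $g(\C)\subset\Omega'$, a contradiction.
\end{proof}

We also use a variant of Bohr's covering theorem.

\begin{lemma}\label{bohr}
Let $g$ be holomorphic in $N=D(a,2s)$. Suppose that $|g(a)|\le t$ and that $|g(z)|>17t$ for some $z\in D(a,s)$. Then $g(N)$ meets every unbounded continuum that meets $\ol{D(0,t)}$.
\end{lemma}

\begin{proof}
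Otherwise $g(N)$ lies in a simply connected domain whose boundary is at distance at most $2t$ from $g(a)$. Let $\phi$ be a Riemann map onto this domain with $\phi(0)=g(a)$. By Koebe's theorem, $|\phi'(0)|\le 8t$. By Schwarz's lemma, $g(z)=\phi(\zeta)$ with $|\zeta|\le\frac12$, so the growth theorem gives $|g(z)-g(a)|\le 2|\phi'(0)|\le16t$, a contradiction.
\end{proof}

Finally, there are Wiman--Valiron rectangles for the iterates of $f$ near every point of $J(f)$. Put
\[
\Pi=\{t:-1\le\re t\le0,\ 0\le\im t\le4\pi\}.
\]

\begin{lemma}\label{rect}
Let $f$ be a \tef\ and let $V$ be an open set meeting $J(f)$. There are arbitrarily large $r$ with the following property. If $|w_0|=r$, then there exist $m\in\N$ and a conformal map $\psi$ from a neighbourhood of $\Pi$ into $V$ such that $f^m(\psi(t))=w_0e^t$.
\end{lemma}

\begin{proof}
Let $a\in V$ be a repelling periodic point, with period $p$ and multiplier $\lambda$, and let $h$ be its Poincar\'e function. Thus $h$ is entire, $h(0)=a$, $h'(0)=1$ and $h(\lambda\zeta)=f^p(h(\zeta))$; in particular, $h$ is transcendental. By Wiman--Valiron theory \cite{Hay}, there are points $\zeta_k$ and integers $\nu_k\to\infty$ such that $h(\zeta_k)\to\infty$ and
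\[
h(\zeta_ke^{t/\nu_k})/h(\zeta_k)\to e^t,\quad\text{locally uniformly in }\C.
\]
Hence, for large $k$, there is a bounded conformal map $\chi$ of $D(0,30)$ such that $h(\chi(t))=h(\zeta_k)e^t$. Put $r=|h(\zeta_k)|$ and write $w_0=h(\zeta_k)e^{i\theta}$ with $0\le\theta<2\pi$. For large $j$, the map $\psi(t)=h(\lambda^{-j}\chi(t+i\theta))$ has the required properties, with $m=pj$.
\end{proof}

\section{Improving a separation of the escaping set}\label{sec:split}

In this section $f$ is a \tef\ with no multiply connected Fatou components, and $X$ is a set such that
\begin{equation}\label{X}
I(f)\cap J(f)\subset X\quad\text{and}\quad f(X)\subset X.
\end{equation}
A \emph{splitting} of $X$ is a pair $(U,V)$ of disjoint open sets whose union contains~$X$. For $\rho>R(f)$, we write
\[
J_\rho=A_\rho(f)\cap J(f)\subset X,
\]
and we call a set \emph{rich} if it meets $J_\rho$ for every $\rho>R(f)$.

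\begin{theorem}\label{thm:rich}
If $X$ has a splitting in which both sets meet $J(f)$, then it has a splitting in which both sets are rich.
\end{theorem}

\begin{proof}
Let $(U,V)$ be the given splitting. The sets $J_\rho$ are non-empty and decreasing, so at least one of $U$ and $V$ is rich. We may assume that $V$ is not, so that
\begin{equation}\label{poor}
J_\rho\subset U,\quad\text{for all large }\rho.
\end{equation}
Fix any $\rho>R(f)$. By the blowing-up property, each of $U$ and $V$ meets $f^{-n}(J_\rho)$ for some $n$, and so contains a component of this subset of $X$. These components are unbounded, by Lemmas~\ref{known}(a) and~\ref{top}(c). By Lemma~\ref{top}(d), there is an unbounded continuum $\Gamma\subset\C\setminus X$.

Suppose first that no component of $\C\setminus\Gamma$ is rich. Then there are distinct components $W_k$, $k\in\N$, and numbers $\rho_k\to\infty$ such that $W_k$ meets $J_{\rho_k}$. The union of the $W_{2k}$ and the union of all the other components form the required splitting.

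So we may assume that $\C\setminus\Gamma$ has a rich component $W$. Apply Lemma~\ref{rect} to $V$, taking $r$ so large that $D(0,r)$ meets both $\Gamma$ and $W$. By Lemma~\ref{top}(a), there is an unbounded continuum $\Gamma'\subset\Gamma\cap\{w:|w|\ge r\}$ containing a point $w_0$ with $|w_0|=r$. Let $m$ and $\psi$ correspond to $w_0$, and put
\[
g=f^m,\qquad Q=\psi(\Pi)\subset V,\qquad \Lambda=Q\cup g^{-1}(\Gamma').
\]
The set $\Lambda$ is closed. Since $g(X)\subset X$, we have
\begin{equation}\label{XL}
X\cap\Lambda\subset Q\subset V.
\end{equation}
The two open arcs
\[
\beta_j=\{\psi(iy):2\pi(j-1)<y<2\pi j\},\quad j=1,2,
\]
lie on $\partial Q$, and $g$ maps each of them onto $\partial D(0,r)\setminus\{w_0\}$. Near a point of $\beta_j\setminus g^{-1}(\Gamma')$, the set $\C\setminus\Lambda$ is the image under $\psi$ of a half-disc. Let $O_j$ be the union of those components of $\C\setminus\Lambda$ whose boundaries meet $\beta_j\setminus g^{-1}(\Gamma')$.

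We claim that $O_1\cap O_2=\emptyset$. If not, there is a simple arc from a point $x_1\in\beta_1\setminus g^{-1}(\Gamma')$ to a point $x_2\in\beta_2\setminus g^{-1}(\Gamma')$ that otherwise lies in $\C\setminus\Lambda$. Complete it to a Jordan curve $\gamma$ by a crosscut of $Q$. Since $|g|<r$ in the interior of $Q$, the curve $\gamma$ does not meet $g^{-1}(\Gamma')$. The crosscut divides $Q$ into two parts, which lie on opposite sides of $\gamma$. One part contains $\psi(0)$ and the other contains $\psi(2\pi i)$, and both these points belong to $g^{-1}(\Gamma')$. So $g^{-1}(\Gamma')$ has a bounded component, contrary to Lemma~\ref{top}(c).

Next we claim that $O_1$ and $O_2$ are rich. Take $\rho>R(f)$ with $M^m(\rho)>r$, and a point $w\in W\cap J_{M^m(\rho)}$. Let $\Omega$ be the component of $W\setminus\ol{D(0,r)}$ that contains $w$. As $W$ is connected and meets $D(0,r)$, there is a point $w'\in W\cap\partial\Omega$ with $|w'|=r$, and $\Omega$ contains all points near $w'$ of modulus greater than $r$. Since $w'\notin\Gamma$, there is $x_j\in\beta_j\setminus g^{-1}(\Gamma')$ with $g(x_j)=w'$. The points outside $Q$ that are close to $x_j$ lie in one component $S_j$ of $g^{-1}(\Omega)$. Now $g(\Lambda)\subset\ol{D(0,r)}\cup\Gamma$, so $S_j\cap\Lambda=\emptyset$ and hence $S_j\subset O_j$. The component of $J_{M^m(\rho)}$ through $w$ is unbounded, so by boundary bumping it contains a compact connected subset of $\Omega$ with more than one point. By Lemma~\ref{cover}, the set $g(S_j)$ meets $J_{M^m(\rho)}$. By \eqref{levels}, the set $S_j$ meets $J_\rho$, which proves the claim.

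Finally, put
\[
U'=U\cap O_1,\qquad V'=V\cup\bigl(U\setminus(\Lambda\cup O_1)\bigr).
\]
These sets are open and disjoint, and they cover $X$ by \eqref{XL}. Both are rich, by \eqref{poor} and the two claims.
\end{proof}

\section{Proofs of Theorem~\ref{thm:I} and Corollary~\ref{cor:IJ}}\label{sec:I}

We deduce both results from the following one.

\begin{theorem}\label{thm:X}
Let $f$ be a \tef\ with no multiply connected Fatou components. Suppose that $X$ satisfies \eqref{X} and has a splitting in which both sets meet $J(f)$. If $D$ is an open disc meeting $J(f)$, then there are unbounded continua $\Phi_\tau\subset I(f)\cap J(f)$, for $\tau\in\{0,1\}^\N$, which meet $D$ and lie in distinct components of $X$, and $f^n\to\infty$ uniformly on their union.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:rich}, there is a splitting $(U_0,U_1)$ of $X$ with both sets rich. Fix numbers $\rho_i>R(f)$, $i\in\N$, with $\rho_i\to\infty$. For $i\in\N$ and $j\in\{0,1\}$, choose $z_{i,j}\in U_j\cap J_{M(\rho_i)}$. Then choose a disc $N_{i,j}\subset U_j$, centred at a periodic point, such that $z_{i,j}$ lies in the concentric disc of half the radius. In the same way, choose $z_0\in D\cap I(f)\cap J(f)$ and a corresponding disc $N_0$ with $\ol{N_0}\subset D$.

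Let $t_1$ be so large that $D(0,t_1)$ contains $N_{1,0}\cup N_{1,1}$ and the orbit of the centre of $N_0$, and choose $k_0\in\N$ with $|f^{k_0}(z_0)|>17t_1$. For $i\ge1$, choose $k_i\in\N$ so large that the number
\[
t_{i+1}=M^{k_i}(\rho_i)
\]
satisfies $M(t_{i+1})>17t_{i+1}$, and $D(0,t_{i+1})$ contains $N_{i+1,0}\cup N_{i+1,1}$ and the orbits of the centres of $N_{i,0}$ and $N_{i,1}$. Then $|f^{k_i}(z_{i,j})|\ge M(t_{i+1})>17t_{i+1}$. By Lemma~\ref{bohr},
\begin{equation}\label{hit}
f^{k_i}(N_{i,j}) \text{ meets every unbounded continuum that meets } \ol{D(0,t_{i+1})},
\end{equation}
and the same holds for $f^{k_0}(N_0)$ and $\ol{D(0,t_1)}$. Put $n_i=k_0+\dots+k_{i-1}$.

Fix $\tau=(\tau_i)\in\{0,1\}^\N$ and $\ell\in\N$. We define unbounded continua $\Psi_{\ell+1},\dots,\Psi_1$ in $I(f)\cap J(f)$, with $\Psi_i$ meeting $D(0,t_i)$, by downward induction. Let $\Psi_{\ell+1}$ be the component of $J_{\rho_{\ell+1}}$ containing $z_{\ell+1,0}$. Given $\Psi_{i+1}$, Lemma~\ref{top}(a) provides an unbounded continuum
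\[
\Psi_{i+1}'\subset\Psi_{i+1}\cap\{w:|w|\ge t_{i+1}\}
\]
that meets $\partial D(0,t_{i+1})$. By \eqref{hit}, some component $\Psi_i$ of $f^{-k_i}(\Psi'_{i+1})$ meets $N_{i,\tau_i}$, and it is unbounded by Lemma~\ref{top}(c). Being a connected subset of $X$ that meets $U_{\tau_i}$, it lies in $U_{\tau_i}$. Also $|f^{k_i}|\ge M^{k_i}(\rho_i)$ on $\Psi_i$, and therefore
\[
|f^k|\ge M^k(\rho_i)\ge\rho_i\ \text{ on }\Psi_i,\quad\text{for } 0\le k\le k_i.
\]

Let $\Phi^\ell$ be a component of $f^{-k_0}(\Psi_1)$ that meets $N_0$. It is an unbounded continuum, and $f^{n_i}(\Phi^\ell)\subset\Psi_i$ for $1\le i\le\ell$. So, for these $i$, every $z\in\Phi^\ell$ satisfies
\begin{equation}\label{closed}
z\in J(f),\qquad f^{n_i}(z)\in\ol{U_{\tau_i}},\qquad |f^n(z)|\ge\rho_i\ \text{ for } n_i\le n\le n_{i+1}.
\end{equation}
These are closed conditions. By Lemma~\ref{top}(b), there is an unbounded continuum $\Phi_\tau$, meeting $\ol{N_0}$, on which \eqref{closed} holds for all $i\in\N$. Hence $\Phi_\tau\subset I(f)\cap J(f)$, and $f^n\to\infty$ on $\Phi_\tau$ at a rate independent of $\tau$. Moreover,
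\[
f^{n_i}(\Phi_\tau)\subset X\cap\ol{U_{\tau_i}}\subset U_{\tau_i},\quad\text{for } i\in\N.
\]
If $\tau_i\ne\tau_i'$ and a connected subset of $X$ contained both $\Phi_\tau$ and $\Phi_{\tau'}$, then its image under $f^{n_i}$ would be a connected subset of $X$ meeting both $U_0$ and $U_1$. This is impossible.
\end{proof}

We do not apply this to $I(f)$ itself, because one side of a splitting of $I(f)$ might be a Baker domain with no escaping boundary points. We avoid this difficulty by using the following result \cite[Theorem~1.2]{RS18}.

\begin{lemma}\label{RSdense}
Let $f$ be a \tef, and let $E\subset I(f)$ satisfy $J(f)\subset\ol E$. If $I(f)$ is disconnected, then infinitely many of its components meet $E$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:I}]
By Lemma~\ref{known}(b), the function $f$ has no multiply connected Fatou components. Let $X$ be the union of those components of $I(f)$ that meet $J(f)$. Then $X$ satisfies \eqref{X}, and its components are components of $I(f)$. By Lemma~\ref{RSdense} with $E=I(f)\cap J(f)$, the set $X$ is disconnected. So it has a splitting in which both sets meet $X$. Each of the two sets contains a whole component of $X$, and so meets $J(f)$. Now apply Theorem~\ref{thm:X}.
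\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:IJ}]
Only $I(f)\cap J(f)$ remains to be considered. If $f$ has a multiply connected Fatou component, then this set has uncountably many components, by \cite[Theorem~1.7]{RSv1}. Otherwise, if it is disconnected, we apply Theorem~\ref{thm:X} with $X=I(f)\cap J(f)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:AR}}\label{sec:AR}

Let $R>R(f)$ be such that $D(0,R)$ meets $J(f)$. For $n\ge0$, let $H_n$ be the component of $\C\setminus A_{M^n(R)}(f)$ that contains $D(0,M^n(R))$. These are the fundamental holes of \cite{RS12}. They are simply connected, by Lemma~\ref{known}(a), and by \eqref{levels} we have
\begin{equation}\label{holes}
f^n(H_0)\subset H_n\quad\text{and}\quad f^n(\partial H_0)\cap H_n=\emptyset.
\end{equation}
We study them by means of inner functions, as Baker and Dom\'inguez \cite{BD99} did for unbounded Fatou components.

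\begin{lemma}\label{sides}
Let $\sigma$ be a crosscut of $H_0$ with distinct finite endpoints, and let $H'$ be a component of $H_0\setminus\sigma$.
\begin{itemize}
\item[(a)] For all large $n$, the set $f^n(H')$ meets every unbounded open subset of~$H_n$.
\item[(b)] If $A_R(f)$ is not a spider's web, then $H'$ is unbounded.
\item[(c)] If $\C\setminus A_{R'}(f)$ contains an unbounded continuum for some $R'>R(f)$, then $H'$ contains a simple polygonal curve tending to $\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take a non-exceptional point $w_0\in D(0,R)$ and Riemann maps $\phi_n\colon\D\to H_n$ with $\phi_n(0)=w_0$, and put $G_n=\phi_n^{-1}\circ f^n\circ\phi_0$. Since $\phi_0$ has finite radial limits almost everywhere, \eqref{holes} shows that $G_n$ is an inner function. The curve $\phi_0^{-1}(\sigma)$ is a crosscut of $\D$ with distinct endpoints \cite[Proposition~2.14]{Pom}. So $D'=\phi_0^{-1}(H')$ contains all points of $\D$ near some non-degenerate closed arc $\alpha\subset\partial\D$.

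At a point of $\partial\D$ across which an inner function does not extend analytically, its cluster set is $\ol\D$ \cite[Theorem~II.6.6]{Gar}. If $\alpha$ contains such a point for $G_n$, then $f^n(H')$ is dense in $H_n$, as required.

Otherwise $G_n$ is analytic across $\alpha$. If $a_1,\dots,a_q$ are distinct zeros of $G_n$, then factoring out the corresponding Blaschke product gives
\[
\frac{d}{d\theta}\arg G_n(e^{i\theta})\ge\sum_{k=1}^q\frac{1-|a_k|^2}{|e^{i\theta}-a_k|^2}\ge\sum_{k=1}^q\frac{1-|a_k|}{1+|a_k|},\quad\text{for } e^{i\theta}\in\alpha.
\]
Some compact subset of $D(0,R)$ contains arbitrarily many disjoint discs meeting $J(f)$. By the blowing-up property, the number of solutions of $f^n(z)=w_0$ in this compact set tends to $\infty$ with $n$. Hence so does the number of zeros of $G_n$ in a fixed compact subset of $\D$. For large $n$, therefore, $\arg G_n$ increases by more than $2\pi$ along $\alpha$. By the reflection principle and the open mapping theorem, $G_n(D')$ then contains an annulus $\{w:1-\eps<|w|<1\}$. Thus $H_n\setminus f^n(H')$ is compact, which proves (a).

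(b) Every $H_n$ is unbounded, by Lemma~\ref{known}(b) and~(c). So $f^n(H')$ is unbounded for large $n$, by part (a), and hence $H'$ is unbounded.

(c) Let $\Gamma$ be such a continuum. For large $n$, it misses $A_{M^n(R)}(f)$ and meets $D(0,M^n(R))$, so $\Gamma\subset H_n$. Fix such an $n$ for which (a) holds. By Lemma~\ref{top}(a), there is an unbounded continuum $\Gamma'\subset\Gamma$ disjoint from the compact set $f^n(\ol\sigma)$. Let $\Omega$ be the component of $H_n\setminus f^n(\ol\sigma)$ containing $\Gamma'$. By part~(a), some component $S$ of $f^{-n}(\Omega)$ meets $H'$. Since $S$ meets neither $\sigma$ nor $\partial H_0$, we have $S\subset H'$. By Lemma~\ref{cover}, the set $S$ meets $f^{-n}(\Gamma')$, and so contains a component of it. The result follows from Lemma~\ref{top}(c) and~(e).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AR}]
The three cases are mutually exclusive. Suppose that (a) fails, so that no $A_R(f)$ is a spider's web, by Lemma~\ref{known}(c).

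First assume that $D(0,R)$ meets $J(f)$. Choose $w\in H_0$ not collinear with two given points of a component of $A_R(f)$. Then continuum many rays from $w$ meet $A_R(f)$; let $Y$ be the set of the first points at which they do so. For distinct $a,a'\in Y$, the segments from $w$ to $a$ and $a'$ form a crosscut $\sigma$ of $H_0$. Let $H'$ and $H''$ be its two sides, and let $\eta\subset H_0$ be a short segment that crosses $\sigma$ once, transversally.

Let $K\subset A_R(f)$ be compact and connected. By Lemma~\ref{sides}(b), we can continue the two ends of $\eta$, within $H'$ and $H''$ respectively, to the exterior of a disc containing $K\cup\ol\sigma$, and join them there. The resulting closed curve misses $K$ and crosses $\sigma$ exactly once, so its winding numbers about $a$ and $a'$ differ. Hence
\begin{equation}\label{nocompact}
\text{no compact connected subset of $A_R(f)$ contains two points of $Y$.}
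\end{equation}

Now suppose that some $\C\setminus A_{R'}(f)$ contains an unbounded continuum. By Lemma~\ref{sides}(c), we can continue the ends of $\eta$ to $\infty$, within $H'$ and $H''$. This gives a Jordan curve in $H_0\cup\{\infty\}$ that crosses $\sigma$ exactly once, and so separates $a$ from $a'$. Hence in this case
\begin{equation}\label{nocomp}
\text{no component of $A_R(f)$ contains two points of $Y$.}
\end{equation}

For general $R>R(f)$, choose $k$ such that $D(0,M^k(R))$ meets $J(f)$, and form the set $Y$ for $M^k(R)$. All its points, with at most one exception, have preimages under $f^k$; choose one for each. By \eqref{levels} and the continuity of $f^k$, this gives continuum many points of $A_R(f)$ with property \eqref{nocompact}, and with property \eqref{nocomp} under the additional supposition.

So (b) holds if some $\C\setminus A_{R'}(f)$ contains an unbounded continuum. (That supposition itself rules out (a), since a spider's web meets every unbounded continuum.) If there is no such continuum, then every $A_R(f)$ is connected, by Lemmas~\ref{known}(a) and~\ref{top}(d), so (b) fails and (c) holds.
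\end{proof}

\section{Proof of Theorem~\ref{thm:c}}\label{sec:c}

We construct $f$ as a limit of polynomials, by repeated approximation in the manner of \cite{EL87}. At each stage we add long thin channels to the hole $H_0$, and we make them spiral around the part of $H_0$ already built. In the limit $H_0$ is unbounded, but it contains no curve tending to $\infty$.

Let $\mathcal G$ be the set of entire functions $g$ such that $|g(z)-z^2|<1/100$ for $|z|\le2$. Each $g\in\mathcal G$ has a repelling fixed point in $D(0,2)$. Also, by Hadamard's three circles theorem, $M(r,g)/r$ is increasing and greater than~1 for $r\ge3/2$. Put
\[
r_n(g)=M^n(2,g)\quad\text{and}\quad L=[0,3].
\]
Each $r_n(g)$ is continuous in $g$ with respect to locally uniform convergence. We say that a compact set $B$ \emph{leads} for a polynomial $p\in\mathcal G$ if $B$ meets $L$ and
\[
\min_{z\in B}|p^n(z)|/r_n(p)\to\infty\quad\text{as } n\to\infty.
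\]

\begin{lemma}\label{step}
Suppose that $B$ leads for a polynomial $p\in\mathcal G$, and let $k\in\N$ and $\eps,T>0$. Then there exist an integer $n\ge k$, a polynomial $q\in\mathcal G$ with $|q-p|<\eps$ on $D(0,T)$, a compact set $B'$ that leads for $q$, bounded domains $W\subset G$ containing~$0$, and a compact connected set $E$ containing~$0$, such that
\begin{itemize}
\item[(a)] $G\cap B=\emptyset$ and $\partial G\subset B'\cup L$;
\item[(b)] $|q^n|>r_n(q)$ on $\partial W$;
\item[(c)] $|q|<r_{n+2}(q)$ on $E$, and $\max_{z\in E}|z|>r_{n+k}(q)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $r_n=r_n(p)$. Choose $n\ge k$ so large that $r_n>T$, that $|p^n|>3r_n$ on $B$, and that $|p(z)|>5|z|$ for $|z|\ge r_n$. Then
\begin{equation}\label{early}
|p^n(z)|\le3r_n\quad\text{implies}\quad |p^j(z)|<r_n\ \text{ for } 0\le j<n.
\end{equation}
Choose $2r_n<a<b<3r_n$ such that the annulus $\{w:a\le|w|\le b\}$ contains no critical value of $p^n$. Let $W$ and $W^+$ be the components containing $0$ of $\{|p^n|<a\}$ and $\{|p^n|<b\}$. They are Jordan domains, and $Z=\ol{W^+}\setminus W$ is a closed annulus on which $p^n$ is a covering map. Since $B$ meets $L$ and misses $\ol{W^+}$, some segment $L'\subset L\cap Z$ joins the two boundary curves of $Z$.

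For $\nu\in\N$, consider the spiral and its preimage
\[
\Sigma=\{a(b/a)^te^{2\pi i\nu t}:0\le t\le1\},\qquad B'=Z\cap p^{-n}(\Sigma).
\]
Let $\gamma$ be a path in $Z$ joining its two boundary curves. If $\gamma$ misses $B'$, then
\[
\arg p^n-2\pi\nu\,\frac{\log(|p^n|/a)}{\log(b/a)}
\]
takes no value in $2\pi\Z$ along $\gamma$, so $\arg p^n$ changes by at least $2\pi(\nu-1)$. If $\gamma$ misses $L'$, then a lift of $\gamma$ to the universal cover of $Z$ lies between two consecutive lifts of $L'$, so the change in $\arg p^n$ is bounded independently of $\gamma$ and $\nu$. We can therefore fix $\nu$ so large that every such $\gamma$ meets $B'\cup L'$, and also that $L'$ meets $B'$. The component $G$ of $\C\setminus(B'\cup L')$ containing $W$ then lies in $W^+$, and (a) follows.

We now construct $q$. Put $q_0=p$ and $s_0=w_0=2r_n$, and let $K_0\subset\{w:|w|>s_0\}$ be a closed Jordan domain with $\Sigma$ in its interior. Suppose that $0\le i<k$, and that we have a polynomial $q_i$, a point $w_i$ of modulus $s_i$, and a closed Jordan domain $K_i\subset\{w:|w|>s_i\}$. Choose $s_{i+1}>M(s_i,q_i)$ with $K_i\subset D(0,s_{i+1})$, and a closed disc $K_{i+1}\subset\{w:|w|>s_{i+1}\}$. Choose an arc $E_i$ from $w_i$ to a point $w_{i+1}$ of modulus $s_{i+1}$, which otherwise lies in $\{w:s_i<|w|<s_{i+1}\}\setminus K_i$. The compact set $\ol{D(0,s_i)}\cup E_i\cup K_i$ has connected complement. By Mergelyan's theorem, there is a polynomial $q_{i+1}$ as close as we wish to $q_i$ on $\ol{D(0,s_i)}$, to the constant $q_i(w_i)$ on $E_i$, and to the centre of $K_{i+1}$ on $K_i$.

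After $k$ steps, choose $s_k<s<s'<\min_{w\in K_k}|w|$, and put
\[
q(z)=q_k(z)+(z/s)^N,\qquad E=[0,w_0]\cup E_0\cup\dots\cup E_{k-1}.
\]
As $N\to\infty$, we have $q\to q_k$ uniformly on $\ol{D(0,s_k)}$. Suppose that the successive approximations are close enough and that $N$ is large enough. Then $q\in\mathcal G$ and $|q-p|<\eps$ on $D(0,T)$. By \eqref{early}, property (b) holds and $q^n(B')\subset K_0$. Moreover,
\[
r_n(q)<s_0,\qquad r_{n+1}(q)>2s_0,\qquad |q|<2M(s_0,q)\ \text{ on } E,
\]
and
\[
q(K_i)\subset K_{i+1},\qquad M(s_i,q)<s_{i+1},\quad\text{for } 0\le i<k.
\]
Hence $r_{n+k}(q)<s_k=|w_k|$ and $r_{n+2}(q)\ge M(2s_0,q)\ge2M(s_0,q)$, which gives~(c).

It remains to check that $B'$ leads for $q$. We know that $B'$ meets $L$ and that $q^{n+k}(B')\subset K_k$. Put $\kappa=\min_{w\in K_k}|w|/s'>1$. For large $N$, we have $\kappa^{N-2}\ge4$ and
\[
\tfrac12(|w|/s)^N\le|q(w)|\le2(|w|/s)^N,\quad\text{for } |w|\ge s'.
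\]
So $|q(w)|/M(r,q)\ge(|w|/r)^2$ whenever $r\ge s'$ and $|w|\ge\kappa r$. By induction,
\[
|q^j(w)|\ge\kappa^{2^j}M^j(s',q)\ge\kappa^{2^j}r_{n+k+j}(q),\quad\text{for } w\in K_k,\ j\ge0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:c}]
The set $B_0=\{3\}$ leads for $p_0(z)=z^2$. For $k=1,2,\dots$, apply Lemma~\ref{step} to $B_{k-1}$ and $p_{k-1}$, and call the resulting objects $n_k$, $p_k$, $B_k$, $W_k$, $G_k$ and $E_k$. Membership of $\mathcal G$ and properties (b) and (c) persist for all entire functions close enough to $p_k$ on a large enough disc. So we can choose $\eps$ and $T$ at the successive stages in such a way that $p_k$ converges locally uniformly to a function $f\in\mathcal G$ that satisfies (b) and (c), in place of $q$, for every $k$.

Write $r_n=r_n(f)$. By (c), there are arbitrarily large $z$ with $|f(z)|<|z|$. As $\mathcal G$ contains no polynomials of degree less than~2, it follows that $f$ is transcendental. Also $R(f)<2$ and $D(0,2)$ meets $J(f)$, so we can define $H_n$ as in Section~\ref{sec:AR}, with $R=2$.

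We first show that $H_0$ is unbounded, which excludes case (a) of Theorem~\ref{thm:AR}. If $H_0\subset D(0,r_l)$, then \eqref{holes} shows that $f^n(H_0)$ is open and closed in $H_n$, so
\[
H_n=f^n(H_0)\subset D(0,r_{n+l}),\quad\text{for } n\in\N.
\]
But by (c), the set $E_k$ lies in $H_{n_k+1}$ and contains a point of modulus greater than $r_{n_k+k}$. This is a contradiction for $k>l$.

By Lemma~\ref{sides}(c), case (b) is excluded if $H_0$ contains no curve tending to $\infty$. Suppose that $\gamma\colon[0,\infty)\to H_0$ is such a curve, with $\gamma(0)=0$. The open sets $\{|f^n|<r_n\}$ increase with $n$, and their union contains $H_0$. So each initial segment $\gamma([0,t])$ lies in $\{|f^{n_k}|<r_{n_k}\}$ for all large $k$, and hence, by (b), in $W_k\subset G_k$.

Choose $t_0$ such that $\gamma([t_0,\infty))\cap L=\emptyset$, and then $k_0$ such that $\gamma([0,t_0])\subset G_k$ for all $k\ge k_0$. Choose $t_1>t_0$ with $\gamma(t_1)\notin G_{k_0}$. There is a largest $k\ge k_0$ such that $\gamma([0,t_1])\not\subset G_k$. Then $\gamma([t_0,t_1])$ meets $\partial G_k\subset B_k\cup L$, and so it meets $B_k$. On the other hand, it lies in $G_{k+1}$, which is disjoint from $B_k$ by (a). This contradiction completes the proof.
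\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

The function we construct has doubly exponential growth on the right of the plane and only exponential growth on the left. On the right, the fast escaping points are held together by preimages of a real ray, much as for $\cosh z$ and $\cosh^2z$ in \cite{Rem,RS12}. On the left, a quasiconformal surgery disconnects them. See \cite{BF} for the standard facts about quasiconformal maps that we use. We write $\Ha^+$ and $\Ha^-$ for the open upper and lower half-planes.

\subsection*{The construction}
Let
\[
h(z)=z+1+e^z,\qquad u=\cosh\circ\, h,\qquad T=u^{-1}([-1,1])=h^{-1}(i\R).
\]
The critical points of $h$ are the points $(2n+1)\pi i$, $n\in\Z$, and $h$ fixes them. It is classical that $h$ maps the strip $\{z:|\im z-2\pi n|<\pi\}$ conformally onto the plane slit along the half-lines $\{w:\re w\le0,\ \im w=(2n\pm1)\pi\}$. Each boundary line of the strip is folded onto a slit at its critical point.

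For fixed $y$, the function $\re h(x+iy)=x+1+e^x\cos y$ increases on $(-\infty,0]$ from $-\infty$ to a non-negative value. So
\[
\Omega=\{z:\re z<0,\ \re h(z)<0\}
\]
is the domain to the left of a curve $\partial\Omega\subset T$, which is a graph over the imaginary axis and passes through all the critical points. By the mapping property of the strips, $T$ consists of $\partial\Omega$ together with two arcs from each critical point to $\infty$. It meets $\R$ only at the real zero $c$ of $h$. Hence $T\cap\Ha^+$ and $T\cap\Ha^-$ are connected, and $\Omega\cap\R=(-\infty,c)$.

The polynomial $P(w)=w-w^3/27$ has critical points $\pm3$ and critical values $\pm2$. It is univalent in $D(0,3)$ and maps $(-3,3)$ onto $(-2,2)$. By quasiconformal interpolation, there is a quasiconformal homeomorphism $\chi$ of $\C$ that commutes with complex conjugation, equals $(P|_{D(0,3)})^{-1}$ near $[-1,1]$, and is the identity outside a compact set. Put
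\[
F(z)=\begin{cases}P(\chi(u(z))),& z\in\Omega,\\ u(z),& z\notin\Omega.\end{cases}
\]
The two formulae agree near $\partial\Omega$, so $F$ is quasiregular. By the measurable Riemann mapping theorem, $F=f\circ\theta$, where $f$ is entire and $\theta$ is a quasiconformal homeomorphism of $\C$. We may assume that both commute with conjugation, that $\theta$ is increasing on $\R$, and that $\theta(c)=-1$. Put
\[
\Omega_0=\theta(\Omega),\qquad \Sigma=\C\setminus\Omega_0,\qquad T_0=\theta(T),\qquad \delta=\Sigma\cap\R=[-1,\infty).
\]

We have $|h(z)|\le|z|+2$ in $\Omega$, and $\theta^{\pm1}$ are H\"older continuous at $\infty$. Hence there is $\beta>1$ such that, for large $|z|$ and large $x>0$,
\begin{equation}\label{growth}
\begin{gathered}
|f(z)|\le\exp(|z|^\beta)\ \text{ if } z\in\Omega_0,\\
|f(z)|\le\exp^2(|z|^\beta),\qquad f(x)\ge\exp^2(x^{1/\beta}),
\end{gathered}
\end{equation}
where $\exp^n$ denotes the $n$th iterate of $\exp$. Also $f(-1)=1$, $f(\delta)=[1,\infty)$, and $f(x)\to-\infty$ as $x\to-\infty$. We may replace $f(z)$ by $f(-1+\lambda(z+1))$ for large $\lambda>0$, changing $\theta$ and $\beta$ accordingly. So we can assume that
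\begin{equation}\label{real}
f(x)\ge x+\tfrac12\ \text{ for } x\in\delta,\qquad f((-\infty,-2])\subset(-\infty,-2].
\end{equation}

The critical values of $f$ are $\pm1$ and $\pm2$. Suppose that $F$ has a finite limit along a curve tending to $\infty$. The cluster set of $u$ along this curve is connected and finite, so $u$ has a finite limit. Since $\cosh$ has no finite asymptotic values, $h$ also has a finite limit, and so $e^z/z\to-1$. Then $\re z=\log|z|+o(1)$, so a continuous branch of $\arg z$ is bounded on the curve. But $\im z-\arg z$ is also bounded, which is impossible. Thus $f$ has no finite asymptotic values.

It follows that $I(f)\subset J(f)$, by \cite[Theorem~1]{EL92}. Since the singular values are real and $f(\R)\subset\R$, it also follows that every $f^k$ maps each component of $f^{-k}(\Ha^\pm)$ conformally onto $\Ha^\pm$.

\subsection*{Rates of escape}
We show that
\begin{equation}\label{rates}
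\delta\subset A(f),\ \text{ and each orbit in $A(f)$ visits $\Omega_0$ only finitely often.}
\end{equation}
Put $\alpha=2\beta$. By \eqref{growth}, there is $R>\max\{1,R(f)\}$ such that, for $|z|\ge R$ and $x\ge R$,
\begin{gather*}
|f(z)|^\alpha\le\exp(|z|^\alpha)\ \text{ if } z\in\Omega_0,\\
|f(z)|^\alpha\le\exp^2(|z|^\alpha),\qquad f(x)^{1/\alpha}\ge\exp^2(x^{1/\alpha}).
\end{gather*}
Hence
\[
\exp^{2n}(R^{1/\alpha})\le f^n(R)\le M^n(R)\le\exp^{2n}(R^\alpha),\quad\text{for } n\in\N.
\]
If $x\ge R^{\alpha^2}$, then $f^n(x)\ge\exp^{2n}(x^{1/\alpha})\ge M^n(R)$. So $\delta\subset A(f)$, by \eqref{real}. If $z\in A_R(f)$, and $v_n$ of the points $z,\dots,f^{n-1}(z)$ lie in $\Omega_0$, then
\[
\exp^{2n}(R^{1/\alpha})\le|f^n(z)|\le\exp^{2n-v_n}(|z|^\alpha).
\]
So $(v_n)$ is bounded, which proves \eqref{rates}.

\subsection*{The set $A(f)$ is disconnected}
By \eqref{real} and \eqref{rates}, the ray $(-\infty,-2]\subset\Omega_0$ does not meet $A(f)$. The domain $V_1=\{x+iy:x<0,\ 3x^2-y^2>27\}$ contains $(-\infty,-3)$, and $P(\partial V_1)=(-\infty,-2]$. The closure of $V_0=\chi^{-1}(V_1)$ is disjoint from $[-1,1]$. Put
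\[
V=\theta(\Omega\cap u^{-1}(V_0)).
\]
Since $u(\partial\Omega)\subset[-1,1]$, we have $\ol V\subset\Omega_0$ and $f(\partial V)\subset(-\infty,-2]$. Hence $\partial V\cap A(f)=\emptyset$. If $x$ is large and negative, then $x+\pi i\in\Omega$ and $u(x+\pi i)$ is large and negative, so $\theta(x+\pi i)\in V\cap f^{-1}(\delta)$. Thus $V$ meets $A(f)$. Since $\delta\subset A(f)\setminus V$, the set $A(f)$ is disconnected.

\subsection*{The set $A(f)$ has countably many components}
Let
\[
C=\{z\in A(f):f^n(z)\in\Sigma\text{ for all } n\ge0\},\qquad C^\pm=C\cap\Ha^\pm.
\]
By \eqref{rates},
\[
A(f)=\bigcup_{k\ge0}f^{-k}(C^+\cup C^-\cup\delta).
\]
Each $f^{-k}(\delta)$ is a locally finite graph, and each $f^{-k}(C^\pm)$ is a countable union of homeomorphic copies of $C^\pm$. So it is enough to show that $C^+$ and $C^-$ are connected.

We have $\partial\Sigma\subset T_0=\Sigma\cap f^{-1}([-1,1])\subset C$. Define an increasing sequence of subsets of $C$ by
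\[
T_{n+1}=T_0\cup\bigl(\Sigma\cap f^{-1}(T_n)\bigr),\quad n\ge0.
\]
Since $f(\delta)=[1,\infty)$, induction gives $T_n\cap\R=\{-1\}$.

We claim that the sets $T_n\cap\Ha^\pm$ are connected. This holds for $n=0$. Assume that it holds for $n$, and let $z\in(T_{n+1}\setminus T_0)\cap\Ha^+$. Then $f(z)\in T_n\setminus\{-1\}$, so $f(z)$ lies in $H$, where $H=\Ha^+$ or $H=\Ha^-$. Let $\psi$ be the branch of $f^{-1}$ on $H$ with $\psi(f(z))=z$. The domain $\psi(H)$ meets neither $\R$ nor $T_0$, so it lies in $\Ha^+\cap\Sigma$. Hence $\psi(T_n\cap H)$ is a connected subset of $T_{n+1}\cap\Ha^+$ containing $z$.

Now let $w\to-1$ along the arc of $T_0\cap H$ that ends at $-1$. Since $f$ has no finite asymptotic values, $\psi(w)$ tends to a point $z'\in\Sigma\cap f^{-1}(-1)\subset T_0$. As $f(-1)=1$, we have $z'\ne-1$, and so $z'\in T_0\cap\Ha^+$. Thus $z$ lies in the same component of $T_{n+1}\cap\Ha^+$ as $T_0\cap\Ha^+$. The lower half-plane is treated in the same way, and the claim follows.

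Finally, $\bigcup_nT_n$ is dense in $C$. For suppose that a disc $N$ meets $C$ and misses every $T_n$. We show by induction that $f^n(N)\subset\Sigma$ for all $n\ge0$. If $f^j(N)\subset\Sigma$ for $0\le j<n$, then $f^n(N)$ misses $T_0$, because $N$ misses $T_n$. So the connected set $f^n(N)$ misses $\partial\Sigma$ and meets $\Sigma$, and therefore lies in $\Sigma$. By Montel's theorem, $N\subset F(f)$, which contradicts $C\subset I(f)\subset J(f)$.

Hence $C^+$ and $C^-$ have dense connected subsets, and so are connected. This completes the proof of Theorem~\ref{thm:A}. \qed

\section{Open questions}\label{sec:open}

The function in Theorem~\ref{thm:A} has infinite order, and the gap between its two rates of growth is essential to the proof.

\begin{question}
Let $f$ be a \tef\ of finite order such that $A(f)$ is disconnected. Must $A(f)$ have uncountably many components?
\end{question}

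The proof of Theorem~\ref{thm:c} gives no upper bound for the growth of the function.

\begin{question}
Can case (c) of Theorem~\ref{thm:AR} occur for a function of finite order?
\end{question}

By Theorem~\ref{thm:AR}, an unbounded continuum in the complement of $A_R(f)$ forces this set to be disconnected. Our proof of Theorem~\ref{thm:I} needs a separation to start from, so it does not decide the corresponding question for $I(f)$, which was raised in \cite[Question~9.2]{RSv1}.

\begin{question}
Can $I(f)$ be connected while its complement contains an unbounded continuum?
\end{question}

\end{document}
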